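# Non-symmetric Macdonald's polynomials for Kac–Moody root systems

Claude

*Autonomous unpublished manuscript*

In [C1] Cherednik proved the duality and the evaluation formula for the non-symmetric Macdonald polynomials of a reduced finite root system, and he expressed the hope that the theory would extend to the elliptic case. The later generalizations, to non-reduced systems [Sa] and to quasi-polynomials [SSV], keep the root system finite.

For infinite root systems one has the difference-elliptic operators of [C4] and the symmetry of trace functions from [ESV]. To our knowledge, the evaluation formula has remained conjectural even for symmetric polynomials of affine type $A$. Etingof and Kirillov [EK] stated it for $t=q^k$. Rains, Sun and Varchenko [RSV] corrected the statement and proved it for $\widehat{\mathfrak{sl}}_2$ and $k=2$. For arbitrary $t$, Shiraishi [Sh] introduced an explicit series and conjectured its bispectral duality, Poincaré duality and evaluation formula. A difference equation for this series was conjectured in [LNS]. The recent papers [DK] and [Sk] concern, respectively, its limit $t\to0$ and conjectural integral identities in rank one.

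Here we construct non-symmetric Macdonald polynomials for every symmetrizable Kac–Moody root system, with generic $q$ and unequal parameters $t$, and prove their duality and evaluation formula. Like characters, they are infinite series in general. For finite root systems we recover the polynomials and the evaluation formula of [C1]. In general, the formula acquires a correction factor supported on the imaginary cone, which we compute for all affine systems of types $A,D,E$. In type $A$ we identify the symmetric series with Shiraishi's. This proves his three conjectures just mentioned, and the conjecture of [LNS], in every rank.

The construction is an ordered product, over all positive rational slopes, of one function with values in the Hecke algebra. Duality amounts to reversing the slopes. Invariance under the Weyl group is checked for one simple root at a time, so only the double affine Hecke algebra of rank one is needed.

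Products over slopes come from wall-crossing [KS]; compare [GM] and the rank one scattering diagram in [Bo]. The Gaussian operator that they produce goes back to [C3], and in finite type $A$ to [LNS]. The infinite Hecke symmetrizers are those of [CM, BKP]. The argument in Sections 6 and 7 that sends $q$ to $0$ and $\infty$ is the rigidity method described in [Ok].

We do not extend the norm formula of [C1]: for an infinite Weyl group, the two factors of the constant term pairing lie in opposite cones. We also do not identify our series with the traces of [EK], so the conjectures of [RSV] are not proved here in their own normalization.

## 1. Kac–Moody root systems

Let $\alpha_i$ $(i\in I)$ be the simple roots of a symmetrizable Kac–Moody algebra, $s_i$ the simple reflections, $W$ the Weyl group, and $R_+$ the set of positive *real* roots. We normalize the invariant form so that $(\alpha_i,\alpha_j)\in\mathbb Z$ and $(\alpha_i,\alpha_i)\in2\mathbb Z_{>0}$. For $\beta\in Q_+=\bigoplus\mathbb Z_{\ge0}\alpha_i$, let $|\beta|$ be its height, and let $|\beta|_i$ be its height with $\alpha_i$ not counted.

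Fix a weight lattice $P\supset Q_+$ on which the form is rational, with dominant cone $P_+$. Each $\mu\in WP_+$ is written uniquely as $\mu=w\lambda$, where $\lambda=\mu_+\in P_+$ and $w$ is shortest.

The parameters $q,t_i$ are independent, except that $t_i=t_j$ when $s_i,s_j$ are conjugate. Put $t_{w\alpha_i}=t_i$ and $q_\alpha=q^{(\alpha,\alpha)/2}$. Let $t_w$ be the product of the $t_i$ along a reduced word for $w$. Let $\rho$ be a formal vector with $q^{(\rho,\alpha_i)}=t_i$.

The ground field $K$ contains the fractional powers of the parameters that occur. By $\deg$ we mean the total degree in the $t_i$, and $\mathcal O=\{c\in K:\deg c\le0\}$. Infinite sums of scalars are taken in the completion for $-\deg$, that is, as series in $t^{-1}$.

*Series.* Put $x^\beta=e^{-\beta}$ and $z_i=x^{\alpha_i}$. A *series* with coefficients in a vector space $M$ is a finite sum of elements of the spaces $e^\nu M[[x]]$, where $M[[x]]=\prod_{\beta\in Q_+}Mx^\beta$. Rational functions are expanded in $K[[x]]$.

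An *$i$-string* of a series is its part supported on a coset of $\mathbb Z\alpha_i$. A series is *$i$-finite* if all these strings are finite. It is *invariant* if it is $i$-finite and $s_i$-invariant for all $i$. An invariant element of $K[[x]]$ is constant when $W$ is finite. In the affine case it is a series in $x^\delta$, where $\delta$ is the minimal imaginary root.

We use the plethystic $\operatorname{Exp}$ and $\operatorname{Log}$, with all variables and parameters treated as monomials. Thus $(z;q)_\infty=\operatorname{Exp}(-z/(1-q))$. With all products over $R_+$, set

$$
\Delta=\prod\frac{(q_\alpha x^\alpha/t_\alpha;q_\alpha)_\infty}{(q_\alpha x^\alpha;q_\alpha)_\infty},\qquad
\Delta'=\prod\frac{(x^\alpha;q_\alpha)_\infty}{(t_\alpha x^\alpha;q_\alpha)_\infty},\qquad
\Gamma=\prod\frac{1-x^\alpha/t_\alpha}{1-x^\alpha},
\tag{1.1}
$$

and let $B=\Delta'/\Delta$, $D=\Delta\Gamma$. A subscript $i$ selects the factor with $\alpha=\alpha_i$. Note that $B$ does not change under $t_\alpha\mapsto q_\alpha/t_\alpha$.

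*Spectral points.* For $\mu=w\lambda$ put

$$
\#\mu=w(\lambda+\rho),\qquad e^\nu(\#\mu)=q^{(\nu,\#\mu)},\qquad \#=\#0 .
$$

Then $\deg x^\beta(\#\lambda)=-|\beta|$, and $\#(s_i\mu)=s_i\#\mu$ if $(\mu,\alpha_i)\neq0$. For finite $W$, our root system is the system $R^\vee$ of [C1], our $e^\nu$ is its $x_{-\nu}$, and $\#$ is its point $t^{-\rho}$.

## 2. Hecke algebras

Let $H$ be the Hecke algebra of $W$, with $(T_i-1)(T_i+t_i)=0$. We use the anti-involution $\top$ fixing the $T_i$, the character $\epsilon(T_i)=1$, and the trace $\operatorname{tr}T_w=\delta_{w,1}$. One has $\operatorname{tr}(T_wT_u^\top)=t_w\delta_{w,u}$. The Demazure–Lusztig operators

$$
\hat T_i=1+\frac{1-t_iz_i}{1-z_i}(s_i-1)
$$

define a representation $h\mapsto\hat h$. Put

$$
G_i(z)=1+\frac{1-z}{1-t_iz}(T_i-1).
$$

For a left $H$-module $M$, let $V_i(M)$ be the space of $i$-finite $M$-valued series $F$ such that

$$
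\hat T_iF=T_iF,\qquad\text{or equivalently}\qquad s_iF=G_i(z_i)F.
\tag{2.1}
$$

Write $\hat T_w=\sum_uc_{w,u}\,u$ with rational functions $c_{w,u}$, and put $c_w=c_{w,1}$.

**Lemma 2.1.**

(i) $c_w=c_{w^{-1}}$.

(ii) *The coefficient of $x^\beta$ in $c_{w,u}$ has degree at most $\min(l(w),|\beta|)$.*

(iii) *If $x^\beta$ occurs in $c_{w,1}$ or $c_{w,s_i}$, then $\min(l(w),l(s_iw))\le\mathrm{const}\cdot|\beta|_i$.*

*Proof.* Consider the anti-involution that fixes functions and sends $s_i$ to $\frac{1-t_iz_i}{t_i-z_i}s_i=\Gamma^{-1}s_i\Gamma$. It fixes each $\hat T_i$ and preserves the coefficient of the identity. This gives (i).

Expand $\hat T_w$ along a reduced word. A term is a walk from $1$ to $u$: at the position $v$, the letter $s_j$ either moves us to $vs_j$ or is skipped. Let $v\alpha_j=\pm\alpha$ with $\alpha\in R_+$, and put $z=x^\alpha$, $t=t_\alpha$. The weights of a positive move, a negative move, a positive skip and a negative skip are

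$$
\frac{1-tz}{1-z},\qquad\frac{t-z}{1-z},\qquad\frac{(t-1)z}{1-z},\qquad\frac{1-t}{1-z}.
$$

Let $g$ be the product of $v$ and the unread part of the word. It goes from $w$ to $u$ and changes only at skips, where it becomes $s_\alpha g$. A negative skip raises $g$ in the Bruhat order. A positive skip shortens it by at most $l(s_\alpha)\le2|\alpha|-1$. If there are $d$ negative moves and $n_\pm$ skips of each sign, then

$$
2d+n_++n_-=l(w)-l(u)\le\sum(2|\alpha|-1)-n_-,
$$

with the sum over positive skips. Hence $d+n_++n_-\le\sum|\alpha|$. Every step contributes at most one factor $t$, and a positive move contributes it only together with $z$. This proves (ii).

For (iii), follow $\min(l(g),l(s_ig))$. Only positive skips with $\alpha\ne\alpha_i$ lower it, each by at most $2|\alpha|$. For these roots $|\alpha|\le\mathrm{const}\cdot|\alpha|_i$, because $s_i\alpha>0$. ∎

Consider the canonical element and its coefficient of the identity:

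$$
\mathcal C=\sum_wt_w^{-1}\,T_w\otimes\hat T_w,\qquad C=\sum_wt_w^{-1}c_wT_w .
$$

By the lemma, $C\in H[[x]]$, its constant term is $1$, and $C^\top=C$. The rank one versions are

$$
\mathcal C^{(i)}=1+t_i^{-1}T_i\hat T_i,\qquad C^{(i)}=\Gamma_i\,G_i(z_i)^{-1}T_i .
$$

**Proposition 2.2.** *For each $i$ one has $C=A\,C^{(i)}$, where $A\in H[[x]]$ is $i$-finite and equals $1$ modulo terms with $|\beta|_i>0$. Multiplication by $A$ preserves every $V_i(M)$.*

*Proof.* Let $\mathcal R$ be the ring of Laurent polynomials localized at all $1-x^\alpha$ with $\alpha\in R_+\setminus\{\alpha_i\}$. Its elements are $i$-finite, and $\mathcal R+\mathcal R\hat T_i$ is a ring.

The sum $\bigoplus(\mathcal R+\mathcal R\hat T_i)u$, over $u$ with $s_iu>u$, is stable under right multiplication by each $\hat T_j$. Indeed, either $u\alpha_j=\alpha_i$ and $u\hat T_j=\hat T_iu$, or $u\hat T_j\in\mathcal Ru+\mathcal Rus_j$ and $s_ius_j>us_j$. So if $\pi$ retains only the terms with $1$ and $s_i$, then $\pi(\hat T_w)\in\mathcal R+\mathcal R\hat T_i$. By Lemma 2.1(iii), only finitely many $w$ contribute to a given string.

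Splitting $W$ into cosets gives $\mathcal C=\mathcal C'\mathcal C^{(i)}=\mathcal C^{(i)}\mathcal C''$. The quadratic relation gives $\hat T_i\mathcal C^{(i)}=T_i\mathcal C^{(i)}$. Therefore

$$
\pi(\mathcal C)=(A_0+A_1\hat T_i)\,\mathcal C^{(i)}=A\,\mathcal C^{(i)},\qquad A=A_0+A_1T_i,
$$

with $i$-finite $A_0,A_1$. The coefficient of the identity yields $C=AC^{(i)}$, and Lemma 2.1(iii) gives the congruence.

Finally, $\pi(\mathcal C)=\mathcal C^{(i)}\pi(\mathcal C'')$ takes values in $V_i(M)$. On this space $\mathcal C^{(i)}=1+t_i^{-1}T_i^2$ is invertible. Hence $A$ preserves it. ∎

Taking for $M$ the trivial module, we see that $\mathfrak m=\epsilon(C)/\Gamma$ is invariant. It is the correction factor of the Hecke symmetrizer [CM, BKP]:

$$
\sum_w t_w^{-1}\hat T_w=\mathfrak m\sum_u u(\Gamma)\,u .
$$

## 3. Basic operator

Define operators by

$$
Z_{\beta,\beta'}e^\nu=q^{(\beta,\beta')/2-(\beta',\nu+\rho)}e^{\nu-\beta},\qquad
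\gamma\,e^\nu=q^{(\nu,\nu)/2+(\nu,\rho)}e^\nu .
$$

Put $X^\beta=Z_{\beta,0}$ and $Y^\beta=Z_{0,\beta}$. Then

$$
Z_{\beta,\beta'}Z_{\eta,\eta'}=q^{((\beta',\eta)-(\beta,\eta'))/2}Z_{\beta+\eta,\beta'+\eta'} .
$$

This algebra has two automorphisms $\tau_\pm$ and an anti-involution $\varphi$:

$$
\tau_+Z_{\beta,\beta'}=Z_{\beta+\beta',\beta'},\qquad
\tau_-Z_{\beta,\beta'}=Z_{\beta,\beta+\beta'}=\gamma Z_{\beta,\beta'}\gamma^{-1},\qquad
\varphi Z_{\beta,\beta'}=Z_{\beta',\beta}.
$$

We allow coefficients in $H$, on which $\varphi$ acts by $\top$. For $F=\sum F_\beta x^\beta$ and $r=b/a$ in lowest terms with $a>0$, put

$$
F[r]=\sum_\beta F_\beta Z_{a\beta,b\beta}.
$$

Thus $F[0]$ is multiplication by $F$. For $r\ge0$, the maps $\tau_-$ and $\tau_+$ replace the slope $r$ by $r+1$ and $r/(r+1)$. For $r>0$ one has $\varphi F[r]=F^\top[1/r]$.

Our basic objects are

$$
\mathbf B=\frac{B\,C}{\epsilon(C)},\qquad
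\Phi=\prod_{0<r<\infty}\mathbf B[r],\qquad
\mathcal T=\Bigl(\prod_{0\le r<1}\mathbf B[r]\Bigr)\gamma .
\tag{3.1}
$$

The products run over rational $r$, increasing from left to right. Modulo terms of any given total height they are finite. In $\mathcal T$ each power of $X$ involves finitely many terms, so $\mathcal T$ acts on series.

Write $\Phi=\sum\Phi_{\beta,\beta'}X^\beta Y^{\beta'}$, and identify it with $\Phi(x,y)=\sum\Phi_{\beta,\beta'}x^\beta y^{\beta'}$. Applying $\varphi$ and $\tau_-$ to the product gives

$$
\Phi(x,y)^\top=\Phi(y,x),\qquad \mathcal T\,\mathbf B\Phi=\mathbf B\Phi\,\gamma .
\tag{3.2}
$$

The second identity is a recursion in powers of $x$. It shows that the coefficient of $x^\beta$ in $\Phi$ is rational in $y$, with a denominator made of the factors

$$
1-q^{(\eta,\eta)/2}y^\eta,\qquad0<\eta\le\beta .
\tag{3.3}
$$

Hence $\Phi e^\nu$ is defined for every $\nu\in P$.

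*Finite type $A$.* For $A_{n-1}$, let $f_n$ be the Noumi–Shiraishi series [NS], recalled in Section 7. We regard it as an operator, with $X$ on the left and $Y$ on the right. In particular

$$
f_2={}_2\phi_1(t,ty;qy;q,qz/t),
$$

and $f_2e^\lambda$ is the Rogers polynomial for dominant $\lambda$. In our notation, Proposition 4.2 of [LNS] reads

$$
\tau_+(f_n)\,\gamma\,\Delta'f_n=f_n\,\gamma .
\tag{3.4}
$$

**Lemma 3.1.** *In type $A_{n-1}$ one has $\Delta f_n=\prod_{0<r<\infty}B[r]$.*

*Proof.* By (3.4), $g=\Delta f_n$ satisfies $g=\tau_+(g)B[1]\tau_-(g)$. Also $g(0,y)=1$, and $g(x,0)=1$ by the $q$-binomial theorem. Since $\tau_\pm$ raise the total height of every term of $g-1$, there is only one such solution. The product is one. ∎

**Proposition 3.2.** *For any root system, $\Delta'^{-1}\mathcal T\Delta'$ preserves every $V_i(M)$.*

*Proof.* Write $z,t,q$ for $z_i,t_i,q_{\alpha_i}$, and put $\omega=\alpha_i/2$. Each $e^\nu$ and each $Z_{\beta,\beta'}$ is a product of a component along $\omega$ and a component orthogonal to it. The orthogonal components commute with rank one operators and do not affect (2.1), so we suppress them.

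Let $V^\pm\subset K[e^{\pm\omega}]$ and $M^\pm\subset M$ be the eigenspaces of $\hat T_i$ and $T_i$ for the eigenvalues $1$ and $-t$. Then $V^+$ consists of the symmetric polynomials, and $V^-=e^\omega(1-tz)V^+$. Condition (2.1) says that each string lies in $V^+\otimes M^+\oplus V^-\otimes M^-$.

By Proposition 2.2, after absorbing an $s_i$-invariant scalar series into $A$,

$$
\mathbf B=A\,\mathbf B_i,\qquad \mathbf B_i=B_i\,G_i(z)^{-1}T_i .
$$

On $M^+$ the function $\mathbf B_i$ equals $B_i$. On $M^-$ it equals $B_i\frac{1-tz}{1-z/t}$, which is $B_i$ with $t$ replaced by $qt$. Put

$$
\Pi_r=\prod_{0\le r'<r}\mathbf B_i[r'],\qquad\mathcal T_i=\Pi_1\gamma .
$$

Let $\mathbb H$ be the rank one double affine Hecke algebra, acting on $V^+\oplus V^-$. On each $V^\pm$ the reflection acts as multiplication by a rational function. So every block $h_{\sigma\sigma'}:V^{\sigma'}\to V^\sigma$ of an element $h\in\mathbb H$ is a difference operator. Let $\mathcal A$ be the span of the operators

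$$
\Delta_i'\,h_{\sigma\sigma'}\,\Delta_i'^{-1}\otimes u,\qquad u\in\operatorname{Hom}(M^{\sigma'},M^\sigma).
$$

This algebra preserves $\Delta_i'V_i(M)$. It contains every string of $A$, since multiplication operators belong to $\mathbb H$.

The Gaussians in $X$ and in $Y$ normalize $\mathbb H$ [C2, §§3.2, 3.3]. The first of them shows that $\tau_+\mathcal A=\mathcal A$.

Next let $p_n(t)$ be the Rogers polynomials, and apply Lemma 3.1 with $n=2$ to the parameters $t$ and $qt$. It shows that the two blocks of $\Delta_i'^{-1}\mathcal T_i\Delta_i'$ have the eigenfunctions

$$
p_n(t)\in V^+,\qquad e^\omega(1-tz)\,p_{n-1}(qt)\in V^-,
$$

both with eigenvalue $q^{n^2/4}t^{n/2}$. These two polynomials span the $n$-th eigenspace of the symmetric Cherednik operator [C1, §4]. So the two blocks together form the Gaussian in $Y$. Therefore $\mathcal T_i$ preserves $\Delta_i'V_i(M)$ and normalizes $\mathcal A$.

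Put $\mathcal A_r=\Pi_r^{-1}\mathcal A\Pi_r$. Since $\Pi_{r+1}=\Pi_1\tau_-(\Pi_r)$ and $\Pi_{r/(r+1)}=\tau_+(\Pi_r)$, we obtain

$$
\mathcal A_{r+1}=\tau_-\mathcal A_r,\qquad\mathcal A_{r/(r+1)}=\tau_+\mathcal A_r .
$$

These two operations generate all non-negative rationals from $0$. Hence the strings of $A[r]$ lie in $\mathcal A_r$. Now

$$
\mathcal T=\prod_{0\le r<1}\bigl(\Pi_r\,A[r]\,\Pi_r^{-1}\bigr)\cdot\mathcal T_i ,
\tag{3.5}
$$

and modulo any given value of $|\beta|_i$ the product is a finite expression in elements of $\mathcal A$. It remains to note that $\Delta'/\Delta_i'$ is $i$-finite and $s_i$-invariant. ∎

## 4. Non-symmetric polynomials

For $\lambda\in P_+$ put

$$
F_\lambda=D^{-1}C\,\Phi e^\lambda=\mathfrak m\,\Delta'^{-1}\mathbf B\Phi\,e^\lambda\in e^\lambda H[[x]].
$$

**Lemma 4.1.** *Let $m\in M$ satisfy $T_im=m$ whenever $(\lambda,\alpha_i)=0$, and put $F=F_\lambda m$. Then $F\in V_i(M)$ for all $i$. For all $w\in W$ one has $wF\in e^\lambda M[[x]]$, and the coefficient of $e^{w\lambda}$ in $F$ is $T_wm$.*

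*Proof.* The space $V_i(M)\cap e^\lambda M[[x]]$ is closed in the $x$-adic topology, because (2.1) bounds its strings from below. It contains an element $F'$ with leading term $e^\lambda m$: take $e^\lambda m$ if $(\lambda,\alpha_i)=0$, and $\mathcal C^{(i)}e^\lambda m$ otherwise.

The operator $\Delta'^{-1}\mathcal T\Delta'$ is triangular on $e^\lambda M[[x]]$, with scalar diagonal entries. The entry at $e^\lambda$ differs from all the others, since $t$ is generic. So its eigenvector $\mathfrak m^{-1}F$ is a limit of polynomials in this operator applied to $F'$. Proposition 3.2 gives $F\in V_i(M)$.

If $ws_j>w$, then applying $w$ to (2.1) gives $ws_jF=G_j(x^{w\alpha_j})\,wF$. The denominator may be expanded because the strings in the direction $w\alpha_j$ are finite. As $G_j(0)=T_j$, induction on length proves the rest. ∎

Take for $M$ the bimodule $\prod_wKT_w$. It contains

$$
C(\#\lambda)=\sum_wt_w^{-1}c_w(\#\lambda)T_w .
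$$

For $h\in H$, the scalar $\operatorname{tr}(C(\#\lambda)h)$ is the coefficient of $f(\#\lambda)$ in $(\hat hf)(\#\lambda)$, for an indeterminate function $f$. If $(\lambda,\alpha_i)=0$, then $z_i(\#\lambda)=t_i^{-1}$, so $(\hat T_if)(\#\lambda)=f(\#\lambda)$. Hence $C(\#\lambda)T_i=C(\#\lambda)$ and, by transposition, $T_iC(\#\lambda)=C(\#\lambda)$.

Define $h_\mu\in H$ for $\mu\in W\lambda$ by

$$
h_\lambda=1,\qquad h_{s_i\mu}=h_\mu\,G_i(z_i(\#\mu))\quad\text{if }(\mu,\alpha_i)>0 .
$$

The Yang–Baxter equations for the $G_i$ make this unambiguous. From the definition of $\hat T_i$,

$$
(\hat h_\mu f)(\#\lambda)=f(\#\mu).
\tag{4.1}
$$

For $\mu=w\lambda$ we now define

$$
\tilde E_\mu=\operatorname{tr}\bigl(F_\lambda\,C(\#\lambda)\,h_\mu\bigr),\qquad
\mathfrak c=\tilde E_0,\qquad
E_\mu=\frac{\tilde E_\mu}{N_\mu\,\mathfrak c},
\tag{4.2}
$$

where

$$
N_\mu=\prod_{\alpha\in R_+,\ w\alpha<0}\frac{t_\alpha-x^\alpha}{1-x^\alpha}(\#\lambda).
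$$

The $E_\mu$ are the *non-symmetric Macdonald polynomials*. The *correction factor* $\mathfrak c=\epsilon(F_0)$ is invariant by Lemma 4.1. All coefficients are rational in $q,t$, and each is computed in finitely many steps from (3.2). By (2.1),

$$
\hat h\tilde E_\mu=\operatorname{tr}\bigl(h^\top F_\lambda C(\#\lambda)h_\mu\bigr)\qquad(h\in H).
\tag{4.3}
$$

**Proposition 4.2.**

(i) *One has $E_0=1$. The difference $E_\mu-e^\mu$ involves only $e^{u\lambda}$ with $u>w$, and $e^\nu$ with $\nu\in WP_+$, $\nu_+<\lambda$.*

(ii) *If $(\mu,\alpha_i)>0$, then $E_{s_i\mu}$ is proportional to $\hat h E_\mu$, where $h=G_i(z_i(\#\mu))$.*

(iii) *If $W$ is finite, then $\mathfrak c=1$ and $E_\mu$ is the polynomial $e_{-\mu}$ of [C1].*

*Proof.* By Lemma 4.1 and (4.1), the coefficient of $e^{u\lambda}$ in $\tilde E_\mu$ is

$$
\operatorname{tr}(C(\#\lambda)h_\mu T_u)=c_{u,w}(\#\mu).
$$

It vanishes unless $u\ge w$, and it equals $N_\mu$ for $u=w$. The same lemma bounds the support. This gives (i), and (ii) follows from (4.3).

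Let $W$ be finite. Then $\mathfrak m=\mathfrak c=1$, and (4.3) says that $F_\lambda C(\#\lambda)h_\mu=\mathcal C\tilde E_\mu$. We claim that for Laurent polynomials $f,g$,

$$
\Gamma\operatorname{tr}\bigl((\mathcal Cf)^\top C^{-1}\mathcal Cg\bigr)=\sum_{w}w(\Gamma fg).
\tag{4.4}
$$

Proposition 2.2 gives $s_i(A)=G_iAG_i^{-1}$, and hence $s_i(C/\Gamma)=G_i(C/\Gamma)G_i$. Also $s_i(\mathcal Cf)=G_i\mathcal Cf$. So the left side is $W$-invariant. Viewed as a combination of the products $u(f)w(g)$, its terms with $w=1$ sum to $\Gamma\operatorname{tr}(\mathcal Cf)g=\Gamma fg$. This proves (4.4).

Specialize $t_\alpha=q_\alpha^{k_\alpha}$ with positive integers $k_\alpha$. The weight $\Theta$ of the inner product in [C1] is then proportional to $e^{2\rho}\Delta\Delta'\Gamma$, and $e^{2\rho}\Delta\Delta'$ is $W$-invariant. By (4.4), the constant term $\langle fg\Theta\rangle$ is proportional to

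$$
\bigl\langle e^{2\rho}\operatorname{tr}\bigl((\Delta'\mathcal Cf)^\top\,\mathbf B^{-1}\,\Delta'\mathcal Cg\bigr)\bigr\rangle .
$$

For the pairing $\langle e^{2\rho}\operatorname{tr}(F^\top F')\rangle$, taking adjoints fixes $X$ and $\gamma$ and inverts $Y$. It sends $\mathcal T$ to

$$
\gamma\prod_{-1<r\le0}\mathbf B[r]=\mathbf B^{-1}\mathcal T\mathbf B .
$$

Thus $\langle E_\mu E_\nu\Theta\rangle=0$ when $\mu_++\rho$ and $\nu_++\rho$ have different lengths. By (i), $\langle E_\mu e^{-\nu}\Theta\rangle=0$ for all $\nu$ with $\nu_+<\lambda$. This holds for a Zariski dense set of $t$, hence identically.

For antidominant $\mu$, these conditions and (i) are the definition of $e_{-\mu}$. The intertwiners of [C1, §4] show that the $e_{-\mu}$ also satisfy (ii), and the elements $h$ in (ii) are invertible. So the two families coincide. ∎

*Symmetric polynomials.* For the trivial module, Lemma 4.1 shows that

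$$
P_\lambda=\Delta^{-1}\epsilon(\Phi)\,e^\lambda,\qquad\text{where }\ \epsilon(\Phi)=\prod_{0<r<\infty}B[r],
$$

is invariant for $\lambda\in P_+$. In particular, $\mathfrak c=\mathfrak m\,P_0$.

## 5. Duality, applications

**Duality Theorem 5.1.** *For any symmetrizable Kac–Moody root system and all $\mu,\nu\in WP_+$, the series $E_\mu(\#\nu)$ converges, and*

$$
E_\mu(\#\nu)\,E_\nu(\#)=E_\nu(\#\mu)\,E_\mu(\#).
$$

**Main Theorem.** *For any symmetrizable Kac–Moody root system and $\mu=w\lambda\in WP_+$,*

$$
E_\mu(\#)=q^{(\lambda,\rho)}\,t_w^{-1}\,\frac{\mathfrak c(\#\lambda)}{\mathfrak c(\#)}\,
\prod_{\alpha\in R_+}\prod_j
\frac{1-q_\alpha^{-j}\,t_\alpha^{-1}q^{-(\rho,\alpha)}}{1-q_\alpha^{-j}\,q^{-(\rho,\alpha)}} .
\tag{5.1}
$$

*Here $0<j\le(\lambda,\alpha^\vee)$ if $w\alpha>0$, and $0<j<(\lambda,\alpha^\vee)$ if $w\alpha<0$.*

For finite $W$ we have $\mathfrak c=1$, and extracting $t_\alpha^{-1}$ from each factor gives the evaluation formula of [C1]. For affine systems of types $A,D,E$, Theorem 6.1 makes (5.1) an explicit infinite product.

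*Proof of both theorems.* Put

$$
H_0=\bigoplus_w\mathcal O\,t_w^{-1}T_w,\qquad L=\bigoplus_w\mathcal O\,T_w .
$$

The quadratic relations show that $H_0$ is a ring and $L$ is an $H_0$-bimodule. Let $t$ denote any one of the $t_i$.

By Lemma 2.1(ii), the coefficient of $x^\beta$ in $C$ lies both in $L$ and in $t^{|\beta|}H_0$. The coefficient of $x^\beta$ in $\mathbf B$ therefore lies in $t^{|\beta|}H_0$. Since $a,b\ge1$ in every factor of $\Phi$, we get $\Phi_{\beta,\beta'}\in t^{|\beta'|}H_0$. Define

$$
\mathcal K(x,y)=C(x)\,\Phi(x,y)\,C(y).
$$

Then $\mathcal K(x,y)^\top=\mathcal K(y,x)$ by (3.2). The coefficient $\mathcal K_{\beta,\beta'}$ lies in $t^{|\beta'|}L$, and so by symmetry

$$
\mathcal K_{\beta,\beta'}\in t^{\min(|\beta|,|\beta'|)}L .
\tag{5.2}
$$

Thus for $h,h'\in H$ and $\lambda,\lambda'\in P_+$, the double series $\operatorname{tr}(h\,\mathcal K(\#\lambda',\#\lambda)\,h')$ converges, and it may be summed in any order.

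By (4.3),

$$
\hat h\tilde E_\mu=e^\lambda D^{-1}\operatorname{tr}\bigl(h^\top\mathcal K(x,\#\lambda)\,h_\mu\bigr).
$$

The coefficients of $D^{\pm1}$ lie in $\mathcal O$. So by (5.2), the coefficients of $\hat h\tilde E_\mu$ have bounded degree. All its $W$-translates are supported in $\lambda-Q_+$, so it converges at every $\#\nu$, and (4.1) applies to it. Likewise $\mathfrak c\in\mathcal O[[x]]$, and its values $\mathfrak c(\#\nu)=\mathfrak c(\#\nu_+)$ are units.

With $\lambda'=\nu_+$ we obtain

$$
\frac{\tilde E_\mu(\#\nu)}{q^{(\lambda,\rho)}D(\#\lambda)}
=\frac{q^{(\lambda,\lambda')}\operatorname{tr}\bigl(h_\nu^\top\mathcal K(\#\lambda',\#\lambda)h_\mu\bigr)}{D(\#\lambda)\,D(\#\lambda')} .
\tag{5.3}
$$

The right side is symmetric in $\mu,\nu$. For $\nu=0$ this symmetry gives

$$
\tilde E_\mu(\#)=q^{(\lambda,\rho)}\,\frac{D(\#\lambda)}{D(\#)}\,\mathfrak c(\#\lambda).
\tag{5.4}
$$

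Consequently $E_\mu(\#\nu)/E_\mu(\#)$ is (5.3) multiplied by $D(\#)\mathfrak c(\#)/(\mathfrak c(\#\lambda)\mathfrak c(\#\lambda'))$. This is symmetric, which proves the duality.

Since $D=\prod(x^\alpha/t_\alpha;q_\alpha)_\infty/(x^\alpha;q_\alpha)_\infty$, the ratio $D(\#\lambda)/D(\#)$ is the product in (5.1) over all $0<j\le(\lambda,\alpha^\vee)$. Division by $N_\mu$ removes the last factor for each $\alpha$ with $w\alpha<0$, and contributes $t_w^{-1}$. So (5.4) gives (5.1). ∎

The same argument, with $\epsilon(\Phi)$ in place of $\mathcal K$, gives the symmetric formula

$$
P_\lambda(\#)=q^{(\lambda,\rho)}\,\frac{\Delta(\#\lambda)}{\Delta(\#)}\,P_0(\#\lambda).
$$

## 6. Affine root systems

Let the root system be the affinization of a finite system of type $A$, $D$ or $E$, with rank $\ell$, Coxeter number $h$ and exponents $m_1,\dots,m_\ell$. We take $(\alpha_i,\alpha_i)=2$ and $t_i=t$. Put

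$$
p=x^\delta,\qquad\kappa=y^\delta,\qquad e(t)=\sum_jt^{m_j},\qquad\sigma(t)=(1-t)(\ell-e(t)).
$$

For $\lambda$ of level $k$ one has $p(\#\lambda)=q^{-k}t^{-h}$. From now on $\Phi$ and $\mathcal T$ denote their images under $\epsilon$.

**Theorem 6.1.** *The correction factor is $\mathfrak c=\mathfrak m P_0$, where*

$$
\mathfrak m=\operatorname{Exp}\Bigl(\frac{p\,\sigma(t^{-1})}{1-p}\Bigr),\qquad
P_0=\operatorname{Exp}\Bigl(\frac p{1-p}\cdot\frac{1-t}{1-q}\cdot\frac{\ell(1-qt^{h-1})-(1-q/t)\,e(t)}{t^h-1}\Bigr).
$$

At $t=q$ this gives $P_0=(p;p)_\infty^\ell$, the imaginary part of the Weyl–Kac denominator.

We use two known results. The first is Macdonald's constant term identity, proved by Cherednik (see [C1, (4.2)] and [MPW, §4]). It states that the part of $\prod_{\alpha\in R_+}\frac{1-x^\alpha}{1-tx^\alpha}$ supported on $\mathbb Z\delta$ is

$$
\operatorname{Exp}\Bigl(\frac{p\,\sigma(t)}{1-p}\Bigr).
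\tag{6.1}
$$

By [MPW, §3], the factor $\mathfrak m$ is (6.1) with $t$ inverted. So only $P_0$ has to be computed.

For the second, call a power series $F$ with constant term $1$ *admissible* if $(1-q)\operatorname{Log}F$ has coefficients in $\mathbb Z[q^{\pm1},t^{\pm1}]$. Theorem 9 of [KS] implies that if $\sum a_du^d$ is admissible, then so is $\sum q^{\mathcal Q(d)}a_du^d$, for every integer-valued quadratic form $\mathcal Q$. Products and monomial substitutions also preserve admissibility.

**Lemma 6.2.**

(i) *The series $\Phi(x,y)$ and $\mathcal T\Delta'$ are admissible.*

(ii) *The coefficient of each $x^\beta$ in $\Phi$ is regular at $q=0$, and*

$$
\Phi|_{q=0}=\operatorname{Exp}\Bigl(\frac{\sigma(t)\,p\kappa}{(1-p)(1-\kappa)}\Bigr).
$$

(iii) *As rational functions of $y$, coefficient by coefficient,*

$$
\Phi(x,y^{-1};q^{-1},t^{-1})=B(x)\,\Phi(x,y;q,t).
$$

*Proof.* Write $B=\sum B_\beta x^\beta$ and $r=b_r/a_r$. Moving all the $Y$ to the right in (3.1) gives

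$$
\Phi(x,y)=\sum_{(\beta_r)}q^{\mathcal Q}\prod_rB_{\beta_r}\,x^{a_r\beta_r}y^{b_r\beta_r},
$$

where

$$
\mathcal Q=\frac12\sum_{r,r'}a_ra_{r'}\min(r,r')\,(\beta_r,\beta_{r'})
=\frac12\int_0^\infty\Bigl\|\sum_{r>s}a_r\beta_r\Bigr\|^2ds .
$$

The form $\mathcal Q$ is integer-valued. So $\Phi$ arises from a product of admissible series in independent variables by a quadratic twist and a monomial substitution. Modulo any given height, only finitely many variables occur. The same is true of $\mathcal T\Delta'$. This proves (i).

The invariant form is positive semidefinite on the root lattice, with radical $\mathbb Z\delta$. Hence $\mathcal Q\ge0$, with equality only if every $\beta_r$ is a multiple of $\delta$. At $q=0$ the series $B$ becomes $\prod\frac{1-x^\alpha}{1-tx^\alpha}$. So the limit is the product of the series (6.1), with $p$ replaced by $p^a\kappa^b$, over all coprime $a,b\ge1$. The denominators (3.3) contain only non-negative powers of $q$, so this is also the limit of the rational functions. This proves (ii).

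Let a bar invert $q,t,Y$. Then $\overline{B[r]}=B[-r]^{-1}$ and $\bar\gamma=\gamma^{-1}$. The operator $\mathcal T'=\bigl(\prod_{0<r\le1}B[r]\bigr)\gamma$ satisfies $\mathcal T'\Phi=\Phi\gamma$, and

$$
\overline{\mathcal T'}=\Bigl(\gamma\prod_{-1\le r<0}B[r]\Bigr)^{-1}=\mathcal T^{-1}.
$$

Thus $\bar\Phi$ satisfies the recursion (3.2) that determines $B\Phi$. ∎

*Proof of Theorem 6.1.* The series $P_0$ is invariant, so it depends only on $p$. The equation $\mathcal T(\Delta'P_0)=\Delta'P_0$ reads

$$
P_0(t^{-h}p)\,\mathcal T\Delta'=P_0(p)\,\Delta' .
$$

By Lemma 6.2(i), the coefficients of $(1-q)\operatorname{Log}P_0$ therefore lie in $\mathbb Q(t)[q^{\pm1}]$.

Put $S(t)=\sigma(t)/(t^h-1)$. Since $\Delta=1$ at $q=0$, Lemma 6.2(ii) gives $\operatorname{Log}P_0=\frac p{1-p}S(t)$ there. Since $\bar\Delta=\Delta'$, Lemma 6.2(iii) shows that $P_0$ is unchanged when $q,t$ are inverted. So at $q=\infty$ we have $\operatorname{Log}P_0=\frac p{1-p}S(t^{-1})$.

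It follows that $(1-q)\operatorname{Log}P_0$ is linear in $q$, and

$$
\operatorname{Log}P_0=\frac p{1-p}\cdot\frac{S(t)-qS(t^{-1})}{1-q}.
$$

The symmetry of the exponents, $e(t^{-1})=t^{-h}e(t)$, gives the stated form. ∎

## 7. The non-stationary Ruijsenaars function

Take type $A_{N-1}^{(1)}$ with $N\ge2$, and index the simple roots periodically by $\mathbb Z$. For $i<k$ put $\alpha_{ik}=\alpha_i+\dots+\alpha_{k-1}$. Write $y^{\alpha_{ik}}=u_k/u_i$, so that $u_{i+N}=\kappa u_i$.

Consider arrays $\theta_{ik}=\theta_{i+N,k+N}\in\mathbb Z_{\ge0}$ $(i<k)$ that vanish for large $k-i$. Such an array has the *rows*

$$
u^{(k)}=\bigl(u_i\,q^{-\sum_{a>k}\theta_{ia}}\bigr)_{i\le k}.
$$

For consecutive rows $v=u^{(k)}$ and $v'=u^{(k-1)}$, let

$$
\psi(v,v')=\prod_{i<j\le k}\frac{(tv_j/v_i;q)_{\theta_{ik}}}{(qv_j/v_i;q)_{\theta_{ik}}}
\prod_{i\le j<k}\frac{(qv'_j/tv_i;q)_{\theta_{ik}}}{(v'_j/v_i;q)_{\theta_{ik}}},
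\tag{7.1}
$$

and define

$$
f(x,y)=\sum_\theta\ \prod_{k\bmod N}\Bigl(\psi(u^{(k)},u^{(k-1)})\prod_{i<k}x^{\theta_{ik}\alpha_{ik}}\Bigr).
\tag{7.2}
$$

By [LNS, §3.1], this is Shiraishi's function, after a rescaling of the variables and the change $t\mapsto q/t$. The same formula with $1\le i<k\le n$ and no periodicity defines $f_n$.

Let $\Delta_N,\Delta_N',B_N$ be obtained from $\Delta,\Delta',B$ by including each imaginary root with multiplicity $N$. Put $\Phi_N=\prod_{0<r<\infty}B_N[r]$. Since $p$ and $\kappa$ are central,

$$
\Phi_N=\Phi\cdot\operatorname{Exp}\Bigl(-N\,\frac{(1-t)(1-q/t)}{1-q}\cdot\frac{p\kappa}{(1-p)(1-\kappa)}\Bigr).
$$

Substituting $\ell=N-1$, $h=N$ and $e(t)=t+\dots+t^{N-1}$ in Theorem 6.1 gives

$$
\Delta_N(x)^{-1}\,\Phi_N(x,\#)=\frac1{(p;p)_\infty}.
\tag{7.3}
$$

**Theorem 7.1.** *One has $\Delta_Nf=\Phi_N$. Consequently:*

(i) *$\Delta_N(x)f(x,y)$ is unchanged by $x\leftrightarrow y$ and by $t\leftrightarrow q/t$;*

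(ii) $f(\#,y)=(q/t;q)_\infty^N\,\Delta_N(y)/(\kappa;\kappa)_\infty$;

(iii) $\tau_+(f)\,\gamma\,\Delta_N'f=f\gamma$.

Parts (i) and (ii) are the duality and evaluation conjectures of [Sh, §1]. Part (iii) is the non-stationary version of (3.4), conjectured in [LNS].

*Proof.* The consequences are immediate. Part (i) is visible in the product, and (iii) is the identity $\Phi_N=\tau_+(\Phi_N)B_N[1]\tau_-(\Phi_N)$. Part (ii) follows from (i), (7.3) and $\Delta_N(\#)=(q/t;q)_\infty^{-N}$.

We prove the identity by showing that $\Omega=\Delta_Nf/\Phi_N$ depends only on $p,\kappa$, and then that it equals $1$.

*Reflection symmetry.* To an operator $g=\sum X^\beta g_\beta(Y)$ with rational $g_\beta$, attach the kernel $g(\xi-\beta,\xi)=g_\beta(q^{-\xi})$. Put

$$
\chi_i(\xi)=t^{(\xi,\alpha_i)/2}\,\frac{(qz/t;q)_\infty}{(qz;q)_\infty},\qquad z=q^{-(\xi,\alpha_i)} .
$$

Call $g$ *$i$-symmetric* if it is $i$-finite and the rational function $g(\xi',\xi)\chi_i(\xi')/\chi_i(\xi)$ is invariant under $s_i$ applied to both arguments. Such operators form an algebra normalized by $\gamma$. Let $f^{(i)}$ be the operator $f_2$ attached to $\alpha_i$. We claim that, in finite or affine type $A$,

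$$
(f^{(i)})^{-1}\Delta^{-1}\Phi\quad\text{is $i$-symmetric.}
\tag{7.4}
$$

Up to a constant, $\chi_i$ is the value of the Rogers polynomial at $\#$. By the rank one duality [C1, §5], an element $h$ of the spherical part of $\mathbb H$ acts on the normalized Rogers polynomials through a reflection-invariant difference operator in their index. This says that $(f^{(i)})^{-1}hf^{(i)}$ is $i$-symmetric.

By (3.2) and (3.5), the operator $g$ in (7.4) therefore satisfies $\mathcal D\gamma g=g\gamma$. Here $\mathcal D$ is $i$-symmetric, and both $\mathcal D$ and $g$ equal $1$ modulo terms with $|\beta|_i>0$. Solve this equation by induction on $|\beta|_i$. Each step divides the kernel by the invariant function $1-q^{((\xi',\xi')-(\xi,\xi))/2}$. This proves (7.4).

By Lemma 3.1, (7.4) applies to the series $f_n$. It has two consequences.

- The operator $f_{n-1}^{-1}f_n$, whose kernel is $\psi$, is $j$-symmetric for $j\le n-2$.
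- The operator $U=(f^{(n-1)})^{-1}f_{n-2}^{-1}f_n$ is $j$-symmetric for $j\le n-3$ and for $j=n-1$.

Return to (7.2), and fix $i$ and all the rows with $k\not\equiv i\pmod N$. The sum over the row $i$ of $\psi(u^{(i+1)},u^{(i)})\psi(u^{(i)},u^{(i-1)})$ involves only finitely many columns. So it is the kernel of $f_{n-2}^{-1}f_n$ for large $n$. Hence the kernel of $(f^{(i)})^{-1}f$ is a sum, finite in each $i$-string, of the products

$$
U\cdot\prod_{k=i+2}^{i+N-1}\psi(u^{(k)},u^{(k-1)}),
$$

where $U$ depends on $u^{(i+1)}$, $u^{(i-1)}$ and $\xi'$.

The reflection $s_i$ exchanges the columns $j,j+1$ for all $j\equiv i$, and so permutes these terms. Regard $\chi=\chi_i$ as a function of $z$, and put

$$
\chi^{(k)}=\prod_{j\equiv i,\ j<k}\frac{\chi(u^{(k)}_{j+1}/u^{(k)}_j)}{\chi(u_{j+1}/u_j)} .
$$

This product is finite, and it is periodic in $k$. By the two consequences above, the expressions

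$$
\psi(u^{(k)},u^{(k-1)})\,\frac{\chi^{(k-1)}}{\chi^{(k)}},\qquad
U\,\frac{\chi^{(i-1)}}{\chi^{(i+1)}}\,\frac{\chi_i(\xi')}{\chi_i(\xi)}
$$

are invariant. All the $\chi^{(k)}$ cancel in their product. Thus $(f^{(i)})^{-1}f$ is $i$-symmetric.

Together with (7.4), this shows that $g=(\Delta^{-1}\Phi)^{-1}f$ is $i$-symmetric for every $i$. Its support is a $W$-stable subset of $Q_+$, so it lies in $\mathbb Z_{\ge0}\delta$. Each coefficient $g_{a\delta}(y)$ is then a $W$-invariant rational function, hence a function of $\kappa$ alone. So $\Omega=\Omega(p,\kappa)$.

*The scalar factor.* Put $t'=q/t$. Let $\Lambda(\kappa,q,t')$ be the coefficient of a fixed power of $p$ in $(1-q)\operatorname{Log}\Omega$. It is a rational function, and we make three observations about it.

First, $f$ is admissible when expanded in $x,y$. Indeed, the factors of (7.1) with $j=i$ are

$$
\frac{(t;q)_{\theta_{ik}}}{(q;q)_{\theta_{ik}}}\,t'^{\,\theta_{ik}},
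$$

and their generating series is admissible by the $q$-binomial theorem. Every other factor is a product of terms $(q^{d(\theta)}u;q)_\infty^{\pm1}$, where $d$ is affine linear and $u$ is a monomial of positive degree in $y$. These are quadratic twists of $(u;q)_\infty^{\pm1}$, so [KS] applies. By Lemma 6.2(i), the $\kappa$-expansion of $\Lambda$ has coefficients that are Laurent polynomials in $q$.

Second, no factor in the denominator of $\Lambda$ involves both $q$ and $\kappa$. For $\Phi_N$ there are no such factors in $q,\kappa$ alone, by (3.3). For $f$ we compare two descriptions of its denominators.

- If $j-i=mN>0$, periodicity gives $\sum_{a>k}\theta_{ja}\ge\sum_{a\ge k}\theta_{ia}$. So the denominators of (7.1) that involve only $q,\kappa$ are of the form $1-q^{-d}\kappa^m$, with $d,m\ge0$.
- Each coefficient of $f$ is the equivariant Euler characteristic of the de Rham complex of an affine Laumon space [Sh, §3]. This space is closed in the moduli space of framed torsion-free sheaves on $\mathbb P^2$ [FFNR], and so is proper over the affine Uhlenbeck space. The coordinate ring of the latter has finitely many weight generators, whose exponents in the two rotation parameters have the same sign [NY]. So the denominators that involve only $q,\kappa$ can be taken of the form $1-q^{d}\kappa^m$, with $d,m\ge0$.

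The two lists have no common irreducible factor involving both variables. With the first observation, this gives $\Lambda\in\mathbb Q(\kappa,t')[q^{\pm1}]$.

Third, with $y$ and $t'$ fixed, all coefficients of $\Omega$ are regular at $q=0$ and $q=\infty$. For $f$ this holds term by term, because (7.1) is a product of ratios $(1-t'^{\pm1}u)/(1-u)$. For $\Delta_N$ it is clear. For $\Phi_N$ it follows from Lemma 6.2(ii) and (iii), since $B$ is symmetric in $t,t'$.

Therefore

$$
\Lambda=\Lambda_0(\kappa,t')+q\,\Lambda_1(\kappa,t').
$$

Shiraishi proved that $f(x,\#)=1/(p;p)_\infty$ [Sh, §1]. By (7.3), $\Lambda$ vanishes at $\kappa=t^{-N}=(t'/q)^N$. For generic $\kappa,t'$ this equation has $N\ge2$ distinct solutions $q$. Hence $\Lambda_0=\Lambda_1=0$, and $\Omega=1$. ∎
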